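\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{tikz}

\title[The crossing number is almost additive]{The crossing number is almost additive for almost all prime knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def \crn {\operatorname{cr}}
\newcommand \sm {\setminus}
\newcommand \T {\mathcal T}
\newcommand \dd {\partial}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{abstract}
We prove that $\crn(K\#L)\ge\crn(K)+\crn(L)-O(\sqrt n\log n)$ for all but a vanishing proportion of the pairs $K$, $L$ of prime knots with at most $n$ crossings. We also prove that, for almost every such~$K$, each prime satellite of~$K$ has at least $\crn(K)-O(\log n)$ crossings.
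\end{abstract}

\maketitle

This note applies a lemma of Belousov and Malyutin~\cite{BM19}, devised for the study of hyperbolic knots, to the additivity of the crossing number under connected sum \cite[Problem~1.65]{Kir97}. Our terminology is that of \cite{BM19} and~\cite{Mal18}. Additivity holds for special families, such as adequate knots~\cite{LT88} and torus knots~\cite{Di04}. For arbitrary knots, Lackenby proved that $\crn(K\#L)\ge\frac1{152}(\crn(K)+\crn(L))$ and that a satellite of~$K$ has at least $10^{-13}\crn(K)$ crossings \cite{La09,La14}. Ketchell~\cite{Ket26} has obtained a satellite bound that grows with the wrapping number. (The preprint~\cite{Kaw26} announces additivity in full; we have not verified it and do not use it.) The closest result on typical knots is \cite[Proposition~2]{Mal19}: the prime knots~$K$ that divide a knot with fewer than $\frac34\crn(K)$ crossings form a vanishing proportion of all prime non-split links.

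We settle the generic, asymptotic form of the problem: for almost all pairs of prime knots, the constant $\frac1{152}$ can be replaced by a quantity tending to~$1$ (Theorem~\ref{th:add}). In particular, almost every such sum has more crossings than either summand, which is the generic case of a conjecture singled out in~\cite{Mal18}. For almost every prime companion and all of its prime satellites, the constant $10^{-13}$ can be replaced in the same way (Theorem~\ref{th:every}). We do not prove exact additivity.

The idea is that if many sums had unexpectedly small diagrams, there would be too many knots with few crossings. To exploit this, one needs to know the number of prime knots to within a subexponential factor. The Wirtinger argument of~\cite{BM19} opens any diagram of a prime knot, at no cost, into a tangle without local knots. We show that two such tangles can be sewn into a prime knot from which both can be recovered (Lemma~\ref{lem:seam}). In the opposite direction, we cut a knot with one or two prime factors along short curves into at most four such tangles (Lemma~\ref{lem:cut}). The two operations give matching bounds, in the spirit of the Hammersley--Welsh bounds for self-avoiding walks~\cite{HW62}.

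Knots are considered up to homeomorphism of~$S^3$, and $K\#L$ denotes any of the connected sums of $K$ and~$L$. Let $P_n$ be the number of prime knots with at most $n$ crossings, and put $\lambda=\limsup_{n\to\infty}\sqrt[n]{P_n}$. By \cite{ES87} and~\cite{Wel92}, we have $1<\lambda<\infty$. The letter $C$ denotes absolute constants, which may change from line to line.

\begin{definition}[locally trivial tangles]
A \emph{$b$-string tangle} is a union of $b$ disjoint properly embedded arcs in a $3$-ball, ending at $2b$ fixed points of the equator. We identify two tangles if a homeomorphism of the ball that is the identity on the boundary takes one to the other. A tangle is \emph{locally trivial} if no smaller ball meets it in a single knotted arc. We denote by $\T(a,b)$ the set of locally trivial $b$-string tangles that have a diagram with at most $a$ crossings.
\end{definition}

A crossing of a knot diagram is \emph{soluble} if the vertical segment joining its two strands lies in a ball that meets the knot in one unknotted arc. The Wirtinger generators at a soluble crossing coincide, so every diagram of a nontrivial knot has an insoluble crossing \cite[Lemma~1]{BM19}. We use the following consequence.

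\begin{lemma}[{\cite[Corollary~1]{BM19}}]
\label{lem:BM}
Every diagram of a prime knot is obtained from a diagram of a locally trivial $2$-string tangle by adding two disjoint arcs without crossings. Hence $P_a\le|\T(a,2)|$.
\end{lemma}

The next lemma turns tangles back into prime knots.

\begin{lemma}
\label{lem:seam}
There is an integer $c$ such that, for all $a,a'\ge0$ and $b\ge2$,
$$
|\T(a,b)|\cdot|\T(a',b)|~\le~N^{cb}\,P_N,\qquad\text{where } N=a+a'+cb.
$$
\end{lemma}

\begin{proof}
Let $T\in\T(a,b)$ and $T'\in\T(a',b)$. Take two disjoint disks in the projection sphere, with boundaries $\gamma$ and~$\gamma'$. Let $B$ and $B'$ be disjoint balls having them as equatorial disks. Place $T$ in~$B$ and $T'$ in~$B'$, and join their endpoints by $2b$ disjoint arcs (\emph{rungs}) in the annulus between $\gamma$ and~$\gamma'$; see Fig.~\ref{fig:seam}. The strings, the rungs, $\gamma$, and $\gamma'$ form a connected $4$-regular spatial graph~$G$ with $4b$ vertices. Let $B_1,\dots,B_{4b}$ be small balls about the vertices, and let $M$ be the closure of their complement. Everything except the strings is chosen independently of $T$ and~$T'$.

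\begin{figure}[ht]
\centering
\begin{tikzpicture}
\draw[line width=1pt] (0,0) circle (0.8);
\draw[line width=1pt] (0,0) circle (1.5);
\foreach \a in {30,90,150,210,270,330}{
\draw[line width=1pt] (\a:0.5)--(\a:1.8);
\fill (\a:0.8) circle (2.2pt);
\fill (\a:1.5) circle (2.2pt);}
\draw (0,0) node {$T$};
\draw (2.3,0) node {$T'$};
\draw (-1.0,0) node {$\gamma$};
\draw (-1.75,0) node {$\gamma'$};
\end{tikzpicture}
\caption{The graph $G$ for $b=3$.}
\label{fig:seam}
\end{figure}

Let $\Gamma$ be the quotient of the figure-eight knot exterior by a strong inversion. This is a $2$-string tangle. Regarded as an orbifold with singular locus of order~$2$, it is hyperbolic; in particular, it is locally trivial and its boundary is incompressible. Fix three diagrams of~$\Gamma$, with differently arranged endpoints, that realize the three pairings of the endpoints. Choose an Euler circuit of~$G$, and fill each $B_i$ with the diagram whose pairing agrees with this circuit. We obtain a knot $S=S(T,T')$, which has at most $N$ crossings if $c$ is large. We show that $S$ is prime and that each knot arises from at most $N^{cb}$ pairs.

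\smallskip
\emph{Step 1. A sphere $F\subset M$ meeting $G$ transversely in at most two points bounds a ball in~$M$ that meets $G$ in the empty set or in an unknotted arc.}

Every edge cut of~$G$ has an even number of edges, and we claim that it has at least four. This is clear if the cut splits the vertices of both circles. If it splits neither, it contains all $2b$ rungs. If it splits exactly one, it contains two edges of that circle and a rung, hence at least four edges.

Thus all vertices lie on one side of~$F$. The other side is a ball $Q\subset M$ that misses $G$ or meets it in a subarc of one edge. Each rung and each edge of $\gamma\cup\gamma'$ lies on an unknotted cycle of~$G$, so it carries no local knot~\cite{Sch49}.

Suppose the edge is a string of~$T$ (the case of $T'$ is the same). Then $F\cap\dd B$ consists of circles in the two open disks $\dd B\sm\gamma$, which miss~$G$. Let $\delta$ be an innermost disk cut off there. Every sphere transverse to~$G$ meets it in an even number of points, so $\dd\delta$ bounds a disk $\delta'\subset F$ missing~$G$. As $G$ is connected, $\delta\cup\delta'$ bounds a ball missing~$G$, and an isotopy across this ball removes~$\dd\delta$. Repeating this, we may assume that $Q\subset B$. The arc is then unknotted because $T$ is locally trivial.

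\smallskip
\emph{Step 2. The four-punctured spheres $\dd B_i$ are incompressible, and $S$ is prime.}

A compressing disk for $\dd B_i$ in $M\sm G$ would cut $M$ into two parts, each joined to~$B_i$ by two edges. One of the parts is adjacent to the ball of some other vertex, so $G$ would have an edge cut with two edges. This is impossible. The spheres are also incompressible inside the~$B_i$, so $S$ is nontrivial.

Now we argue as in~\cite{Lic81}. Let $F$ be a sphere meeting $S$ in two points. If $F$ meets $\bigcup\dd B_i$, then one of the innermost disks on~$F$ has at most one puncture. Its boundary bounds a disk with the same number of punctures in some~$\dd B_i$. By Step~1 and the local triviality of~$\Gamma$, the two disks are parallel, and the intersection can be reduced. So we may assume that $F$ lies in~$M$ or in some~$B_i$. In both cases $F$ bounds a ball meeting $S$ in an unknotted arc.

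\smallskip
\emph{Step 3. A homeomorphism $h$ of $M$ that is the identity on $\dd M$ and takes the graph of $(T_1,T_1')$ to the graph of $(T_2,T_2')$ exists only if $T_1=T_2$ and $T_1'=T_2'$.}

Let $G_1$ and $G_2$ be the two graphs, and let $X_1,X_2\subset M$ be their exteriors. The map $h$ preserves each edge $e$ of~$\gamma$. After an isotopy, it acts on a tube about $e\cap M$ by some number $j_e$ of full twists. The sphere $\dd B$ meets each of $X_1$ and $X_2$ in the same two disks. If $\alpha$ is the boundary of one of them, then both $\alpha$ and $h(\alpha)$ bound disks in~$X_2$. Hence $\sum_e j_e\mu_e=0$ in $H_1(X_2)$, where $\mu_e$ is a suitably oriented meridian of~$e$.

Alexander duality identifies $H_1(X_2)$ with $H^1(G_2)$, and $\mu_e$ with the cochain dual to~$e$. Deleting the open edges of~$\gamma$ leaves $G_2$ connected, so the classes $\mu_e$ are linearly independent. Therefore all $j_e$ vanish.

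Since $X_2$ is irreducible, the images of the two disks are isotopic to the disks themselves relative to their boundaries. We may thus assume that $h$ is the identity on $\dd B\cap M$. Extending $h$ by the identity over the~$B_i$ and restricting it to~$B$, we get $T_1=T_2$. The same argument with $\gamma'$ gives $T_1'=T_2'$.

\smallskip
\emph{Step 4. Counting the pairs that give a fixed knot~$S$.}

Regard $(S^3,S)$ as an orbifold with singular locus of order~$2$. It is irreducible because $S$ is prime. By~\cite{BS87}, it contains a minimal family of disjoint incompressible tori and four-punctured spheres that cuts it into atoroidal and Seifert fibered pieces, and this family is unique up to isotopy. Fix one model of $(S^3,S)$ together with this family.

At most $CN$ of the pieces are homeomorphic to~$\Gamma$. Indeed, they lift to disjoint figure-eight knot exteriors with incompressible boundary in the double branched cover of~$S$. The cover has a triangulation with at most $CN$ tetrahedra, so the Kneser--Haken finiteness theorem applies.

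Suppose that $S(T,T')=S$. As $\Gamma$ is hyperbolic, Step~2 shows that the balls $B_i$ are pieces of the splitting. So there is a homeomorphism onto the model that takes each $B_i$ to a piece. For each $i$ we record:
\begin{itemize}
\item which of the three diagrams of $\Gamma$ was used in~$B_i$;
\item the piece to which $B_i$ is taken;
\item the isotopy class of the resulting map of four-punctured spheres.
\end{itemize}
The last item has boundedly many values once the first two are given. This is because a self-homeomorphism of~$\Gamma$ lifts to the figure-eight knot exterior, where it preserves the meridian and the longitude up to sign, and only finitely many mapping classes of the four-punctured sphere preserve two given slopes.

Hence there are at most $(CN)^{4b}$ records. By Step~3, a record determines $(T,T')$. Enlarging $c$, we obtain the lemma.
\end{proof}

Take $b=2$ and use Lemma~\ref{lem:BM}, or take $T'$ without crossings. This gives the following corollary.

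\begin{cor}
\label{cor:seam}
Put $c_1=2c$. For $a,a'\ge3$ we have
\begin{equation}
\label{eq:super}
P_a\,P_{a'}~\le~(a+a'+c_1)^{c_1}\,P_{a+a'+c_1}.
\end{equation}
For $a\ge0$ and $b\ge2$ we have
\begin{equation}
\label{eq:tangles}
|\T(a,b)|~\le~(a+cb)^{cb}\,P_{a+cb}.
\end{equation}
\end{cor}

We now turn to cutting. The curves we use were applied to knot diagrams in~\cite{MPSS19}.

\begin{definition}[carvings and knotted cells]
A \emph{carving} of a knot diagram $D\subset S^2$ is a family of disjoint circles, transverse to~$D$, that cuts $S^2$ into small disks about the crossings and pairs of pants containing no crossings. Its \emph{width} is the largest number of points in which one of the circles meets~$D$. A \emph{cell} is a disk bounded by one of the circles. Each pair of pants is surrounded by three cells, and each cell with more than one crossing is the union of a pair of pants and two smaller cells, its \emph{children}. A cell is \emph{knotted} if its tangle is not locally trivial. It is \emph{critical} if it is knotted and its children are not.
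\end{definition}

A cell with one crossing is not knotted, so every knotted cell contains a critical one. For a prime knot, a knotted cell makes all crossings outside it soluble. We cannot rule out such cells in minimal diagrams, and the next lemma is arranged so as to allow for them.

A minimal diagram of a nontrivial knot with at most $n$ crossings has a carving of width at most $C\sqrt n$. Indeed, such a diagram is a $2$-connected plane graph of degree~$4$. Repeated use of the planar separator theorem~\cite{LT79} shows that its carving width is at most $C\sqrt n$. By \cite[(5.1)]{ST94}, this width is attained by a decomposition in which both sides of every cut are connected, and such cuts are realized by disjoint circles; see also~\cite{MPSS19}.

Let $Q_n$ be the number of unordered pairs $\{K,L\}$ of prime knots, with $K=L$ allowed, such that some sum $K\#L$ has at most $n$ crossings.

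\begin{lemma}
\label{lem:cut}
Let $n\ge3$.

{\rm(i)} There are real numbers $n/2\ge a_1\ge a_2\ge a_3\ge0$ with sum~$n$ such that
$$
P_n~\le~e^{C\sqrt n\log n}\prod_{i=1}^3P_{\lceil a_i+C\sqrt n\rceil}.
$$

{\rm(ii)} There are real numbers $a_1,\dots,a_4\ge0$ with sum~$n$ such that
$$
Q_n~\le~e^{C\sqrt n\log n}\prod_{i=1}^4P_{\lceil a_i+C\sqrt n\rceil}.
$$
\end{lemma}

\begin{proof}
In both parts we fix a minimal diagram and a carving of width at most $C\sqrt n$.

(i) Let $K$ be prime with $\crn(K)\le n$. The pieces of the carving are arranged in a trivalent tree whose leaves are the crossings. Hence some pair of pants is surrounded by three cells with at most $n/2$ crossings each. If none of them is knotted, then $K$ is determined by their three locally trivial tangles and the arcs in the pair of pants.

Otherwise one of them contains a critical cell~$d$. By unique factorization~\cite{Sch49}, $K$ is the only nontrivial knot tied locally in the tangle of~$d$. So $K$ is determined by the two locally trivial tangles of the children of~$d$ and the arcs between them. These tangles have at most $n/2$ crossings in total.

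(ii) Let $\crn(K\#L)\le n$. Suppose first that some pair of pants is surrounded by three cells that are not knotted. Then their tangles and the arcs between them determine $K\#L$, and hence $\{K,L\}$.

Otherwise there is a critical cell~$d$. The cell complementary to~$d$ must be knotted, since together with the children of~$d$ it surrounds a pair of pants. It therefore contains a critical cell~$d'$, which is disjoint from~$d$. The tangles of $d$ and~$d'$ contain local knots in disjoint balls. By unique factorization, each of the two tangles contains exactly one nontrivial local knot type, and these types are $K$ and $L$ in some order. So $\{K,L\}$ is determined by the four locally trivial tangles of the children of $d$ and~$d'$, together with the arcs in two pairs of pants.

In every case the cells used are disjoint, so their tangles have at most $n$ crossings in total. There are polynomially many choices for their numbers of crossings and strings. A system of at most $C\sqrt n$ disjoint arcs in a pair of pants can be chosen in at most $e^{C\sqrt n}$ ways up to homeomorphism. Twisting about a boundary circle is absorbed by rotating the adjacent cell.

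By~\eqref{eq:tangles}, a locally trivial tangle with $a\le n$ crossings and at most $C\sqrt n$ strings can be chosen in at most $e^{C\sqrt n\log n}P_{\lceil a+C\sqrt n\rceil}$ ways. (There is only one locally trivial $1$-string tangle.) We bound the sum over the numbers of crossings by the number of terms times the largest term. Finally, we increase the $a_i$ until their sum is~$n$, keeping $a_i\le n/2$ in part~(i).
\end{proof}

Corollary~\ref{cor:seam} and Lemma~\ref{lem:cut} determine $P_n$ to the accuracy we need.

\begin{thm}
\label{th:growth}
For all $n\ge3$ we have
$$
\lambda^{\,n-C\sqrt n\log n}~\le~P_n~\le~\lambda^{\,n+C\log n}
\qquad\text{and}\qquad
Q_n~\le~\lambda^{\,n+C\sqrt n\log n}.
$$
\end{thm}

\begin{proof}
Put $n_j=2^j(n+c_1)-c_1$, so that $n_0=n$ and $n_{j+1}=2n_j+c_1$. Applying \eqref{eq:super} with $a=a'$ repeatedly, we get
$$
\log P_n~\le~2^{-j}\log P_{n_j}+c_1\sum_{i=1}^j2^{-i}\log n_i .
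$$
Letting $j\to\infty$ gives the upper bound for~$P_n$. The bound for $Q_n$ follows from it and Lemma~\ref{lem:cut}(ii).

For the lower bound, put $f(n)=n\log\lambda-\log P_n$. We have just shown that $f(n)\ge-C\log n$. We claim that there is a constant~$A$ such that, for every sufficiently large~$m$, the inequality
\begin{equation}
\label{eq:bad}
f(k)~\ge~\frac{k}{\sqrt m}+A\sqrt k\log k
\end{equation}
fails for some integer $k\in[m,4m]$.

Suppose that \eqref{eq:bad} holds on this whole interval. We prove it for all $k>4m$ by induction. Apply Lemma~\ref{lem:cut}(i) to~$k$, and put $k_i=\lceil a_i+C\sqrt k\rceil$. Then $k_i<k$, and
$$
f(k)~\ge~f(k_1)+f(k_2)+f(k_3)-C\sqrt k\log k .
$$
We have $k/3\le a_1\le k/2$ and $a_2\ge(k-a_1)/2$. It follows that $k_1,k_2\ge k/4>m$ and $\sqrt{a_1}+\sqrt{a_2}\ge1.15\sqrt k$. By the induction hypothesis,
$$
f(k_1)+f(k_2)~\ge~\frac{a_1+a_2}{\sqrt m}+1.15\,A\sqrt k\,\log\frac k4 .
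$$
If $k_3\ge m$, then $f(k_3)\ge a_3/\sqrt m$. If $k_3<m$, then $a_3/\sqrt m<\sqrt k$, and so $f(k_3)\ge a_3/\sqrt m-\sqrt k-C\log k$. For large $m$ we obtain
$$
f(k)~\ge~\frac k{\sqrt m}+(1.1A-C_0)\sqrt k\log k,
$$
where $C_0$ depends on neither $A$ nor~$m$. With $A=10C_0$, this completes the induction. But then $\log\sqrt[k]{P_k}\le\log\lambda-1/\sqrt m$ for all $k\ge m$, contrary to the definition of~$\lambda$. The claim is proved.

Now let $n$ be large. The claim, with $m=\lfloor n/8\rfloor$, gives an integer $k$ with $\lfloor n/8\rfloor\le k\le n/2$ and $f(k)\le C\sqrt n\log n$. Put $n'=n-k-c_1$, so that $3\le n'\le7n/8$. By~\eqref{eq:super},
$$
f(n)~\le~f(k)+f(n')+C\log n~\le~f(n')+C\sqrt n\log n .
$$
We repeat this until $n'$ is bounded. The error terms are dominated by a geometric series, so $f(n)\le C\sqrt n\log n$.
\end{proof}

We can now prove the main result.

\begin{thm}
\label{th:add}
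Let $3\le m\le n$ and $t\ge0$. Among the pairs $(K,L)$ of prime knots with $\crn(K)\le n$ and $\crn(L)\le m$, the proportion for which some sum $K\#L$ has at most $n+m-t$ crossings is at most
$$
\lambda^{\,C\sqrt n\log n-t}.
$$
In particular, for all but a proportion $\lambda^{-\sqrt n}$ of these pairs, every sum $K\#L$ satisfies
$$
\crn(K)+\crn(L)-C\sqrt n\log n~\le~\crn(K\#L)~\le~\crn(K)+\crn(L).
$$
If $K$ and $L$ are chosen uniformly and independently among the prime knots with at most $n$ crossings, then, as $n\to\infty$, the ratio $\crn(K\#L)/(\crn(K)+\crn(L))$ tends to~$1$ in probability, and $\crn(K\#L)>\max\{\crn(K),\crn(L)\}$ with probability tending to~$1$.
\end{thm}

\begin{proof}
By Theorem~\ref{th:growth}, the number of pairs in question is at most
$$
2\,Q_{\lfloor n+m-t\rfloor}~\le~\lambda^{\,n+m-t+C\sqrt n\log n},
$$
whereas the number of all pairs is $P_nP_m\ge\lambda^{\,n+m-C\sqrt n\log n}$. This proves the first assertion. Taking $t$ to be a large multiple of $\sqrt n\log n$, we see that all but a proportion $\lambda^{-\sqrt n}$ of the pairs satisfy
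$$
\crn(K\#L)~>~n+m-t~\ge~\crn(K)+\crn(L)-t .
$$
The upper bound for $\crn(K\#L)$ is obvious. For $m=n$ we have $t=o(n)$, which gives the last two assertions.
\end{proof}

The same estimates give a statement in which only one knot is required to be typical.

\begin{thm}
\label{th:every}
All but a proportion $O(1/n)$ of the prime knots $K$ with at most $n$ crossings have both of the following properties.

{\rm(i)} For every prime knot $L$ we have $\crn(K\#L)\ge\crn(K)-C\sqrt n\log n$.

{\rm(ii)} For every prime satellite $S$ of $K$ we have $\crn(S)\ge\crn(K)-C\log n$.
\end{thm}

\begin{proof}
(i) At most $2Q_{n-t}$ prime knots $K$ admit a prime $L$ with $\crn(K\#L)\le n-t$. By Theorem~\ref{th:growth}, this is at most $P_n/n$ when $t$ is a large multiple of $\sqrt n\log n$.

(ii) An essential torus in a knot exterior is isotopic to a JSJ torus unless it is a vertical torus in a composing space, in which case it bounds the exterior of a composite knot (see~\cite{Bud06}). By the Kneser--Haken theorem, a knot with at most $n$ crossings therefore has at most $Cn$ prime companions. So at most $CnP_{n-t}$ prime knots have a prime satellite with at most $n-t$ crossings. By~\eqref{eq:super},
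$$
\frac{Cn\,P_{n-t}}{P_n}~\le~\frac{Cn^{c_1+1}}{P_{t-c_1}} .
$$
By Theorem~\ref{th:growth}, the right-hand side is $O(1/n)$ when $t$ is a large multiple of $\log n$.
\end{proof}

\begin{remark}
The term $\sqrt n\log n$ comes from the width of the carving and from the count in Step~4 of Lemma~\ref{lem:seam}. We conjecture that it can be replaced by $\log n$ in Theorems~\ref{th:growth}--\ref{th:every}. Our argument does not identify any particular pair of knots for which the inequalities hold, and it gives no way to distinguish a bounded failure of additivity from no failure at all.
\end{remark}

\end{document}
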